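\documentclass[12pt]{article}

\usepackage{theorem}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}

\theoremstyle{change}
\theorembodyfont{\normalfont}
\newtheorem{atom}{}[section]

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Aff}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title{On smooth ambient spaces for non-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{}
\footnotetext{{\itshape Key words:} embedding theorem, non-projective variety, ample family, resolution property.}
\footnotetext{{\itshape Mathematics subject classification (2020):} 14E25, 14A20, 14L30, 14M25.}

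\begin{abstract}
We show that a variety over an arbitrary field can be embedded into a {\itshape smooth complete} variety if and only if it has an ample family of invertible sheaves. The ambient variety can be chosen rational, and as the base change of a smooth proper scheme over the integers. We also show that a separated algebraic space with enough vector bundles embeds into a smooth separated algebraic space. In particular, every complete complex algebraic surface, even one with trivial Picard group, lies in a rational Moishezon manifold.
\end{abstract}

\section{Introduction}

The purpose of this paper is to determine which varieties can be embedded into {\itshape smooth} varieties. Varieties are understood to be separated, and an {\itshape embedding} is a locally closed immersion.

There is a classical necessary condition. A noetherian scheme $X$ is called {\itshape divisorial}, or is said to have an {\itshape ample family}, if it is covered by affine open sets of the form $X_s$, where $s$ is a section of some invertible sheaf. Regular separated noetherian schemes are divisorial by Borelli \cite[4.2]{Borelli} and Illusie \cite[II, 2.2.7]{SGA6}, and the property passes to subschemes. So the normal proper surface with $\Pic=0$ constructed by Schr\"oer \cite{Schroeer} lies in no smooth variety. Earlier examples of varieties without smooth embeddings are due to Nagata \cite{Nagata58} and Horrocks \cite{Horrocks}.

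The known sufficient conditions come from toric geometry. W\l odarczyk \cite{Wlodarczyk} proved that a normal variety embeds into a toric variety if and only if any two of its points have a common affine neighborhood. Hausen \cite{Hausen} proved that a variety embeds into a {\itshape smooth} toric variety if and only if these neighborhoods can be taken of the form $X_s$. Both conditions already fail for Hironaka's smooth non-projective threefold. For arbitrary divisorial schemes there are the embedding theorems of Hausen \cite{Hausen}, Brenner and Schr\"oer \cite{BS} and Zanchetta \cite{Zanchetta}, but their ambient schemes are in general {\itshape not separated}.

\bigskip
We prove that the classical necessary condition is sufficient, and that the ambient scheme can even be taken proper.

\medskip\noindent
{\bfseries Theorem A.} {\itshape Let $X$ be a separated scheme of finite type over a noetherian ring $R$. Then $X$ is divisorial if and only if there is a smooth proper $\ZZ$-scheme $\bar Y$ and an embedding $X\subset \bar Y_R$. One can choose $\bar Y$ with geometrically integral rational fibres.}

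\medskip
Thus a variety over a field is a subvariety of a smooth variety if and only if it is divisorial. For example, every $\QQ$-factorial variety is a subvariety of a smooth complete rational variety. The proof does not use resolution of singularities.

For spaces with few invertible sheaves we turn to vector bundles. Recall that $X$ has the {\itshape resolution property} if each coherent sheaf is a quotient of a vector bundle.

\medskip\noindent
{\bfseries Theorem B.} {\itshape Let $X$ be a separated algebraic space of finite type over a noetherian ring $R$, and assume that $X$ has the resolution property. Then there is a closed embedding $X\subset Y_R$, where $Y$ is a smooth separated algebraic space of finite type over $\ZZ$ that again has the resolution property. If $R$ contains $\QQ$, there is an embedding $X\subset\bar Y_R$, where $\bar Y$ is a smooth proper rational algebraic space over $\QQ$.}

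\medskip
The first assertion also holds for stacks with finite diagonal, see \ref{quotient}. Separated 2-dimensional schemes of finite type over a field have the resolution property, by Schr\"oer and Vezzosi \cite{SV} in the normal case and by Gross \cite{Gross12} in general. Hence {\itshape every such surface is a closed subspace of a smooth separated algebraic space}. In particular, the complex surfaces of \cite{Schroeer} all lie in rational Moishezon manifolds. In contrast, Hausen and Schr\"oer \cite{HS} found normal surfaces that lie in no toric prevariety with affine diagonal.

\bigskip
As in the papers quoted above, we first embed $X$ into a smooth non-separated quotient of an open set in a representation. We then pass to a bundle of affine spaces over this quotient. The bundle has a section over $X$, but it is so strongly twisted away from $X$ that its total space is separated. This is a relative variant of Jouanolou's trick \cite{Jouanolou}. For divisorial schemes the resulting equations are simple enough to be compactified by hand. Here we use the idea of tropical compactifications \cite{Tevelev}, together with a polyhedral version of the blowing-up and gluing argument behind Nagata's theorem \cite{Nagata63}.

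Throughout, $R$ is a noetherian ring and $X$ is nonempty. It would be interesting to know whether the ambient space in Theorem B can be chosen proper in positive characteristic as well.

\section{A quotient without doubled points}
\label{separation}

In this section we enlarge a proper group action on a singular scheme to a proper action on a smooth scheme. The idea is to replace the equations $f=0$ by equations saying that $f$ is divisible by a high power of an ideal which vanishes at the fixed points.

\begin{atom}
\label{data}
Let $G$ be either the group scheme $\GL_n$ over $\ZZ$ or its diagonal torus. A {\itshape representation} is a free $\ZZ$-module of finite rank with a linear $G$-action; we regard it as an affine space over $\ZZ$. Suppose we are given representations $V,A,F$ and equivariant morphisms
$$
t:V\ra A,\qquad f:V\ra F,
$$
with components $t_\alpha,f_e\in\ZZ[V]$. We make two assumptions.
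\begin{itemize}
\item[(a)] The morphism $t$ vanishes at each field-valued point of $V$ that is fixed by a nontrivial cocharacter of the diagonal torus.
\item[(b)] For all $\alpha,\beta$ and each matrix entry $\gamma(g)$ of $g$ or $g^{-1}$, there is an $\ell\geq0$ such that the function $u=t_\alpha(v)^\ell\, t_\beta(gv)^\ell\,\gamma(g)$ on $G\times V$ satisfies an identity
\begin{equation}
\label{identity}
u^r+H_1(v,gv)u^{r-1}+\cdots+H_r(v,gv)=\sum_e P_e(g,v)f_e(v)
\end{equation}
with $r\geq1$, $H_i\in\ZZ[V\times V]$ and $P_e\in\ZZ[G\times V]$.
\end{itemize}
Let $U\subset V$ be the invariant open set where $t\neq0$. For $m\geq1$, consider the invariant closed subscheme
$$
Q=\left\{(v,y)\mid y(t(v)^{\otimes m})=f(v)\right\}\subset U\times\Hom(A^{\otimes m},F).
$$
In coordinates it is given by the equations
\begin{equation}
\label{equations}
\sum_J t_J\,y_{eJ}=f_e,
\end{equation}
where $J=(\alpha_1,\ldots,\alpha_m)$ and $t_J=t_{\alpha_1}\cdots t_{\alpha_m}$. Over the open set $t_\alpha\neq0$ we can solve for the variables $y_{eJ}$ with $J=(\alpha,\ldots,\alpha)$. So $Q\ra U$ is a Zariski locally trivial bundle of affine spaces, and $Q$ is quasi-affine and smooth over $\ZZ$. Over the subscheme $f=0$ the bundle has the equivariant section $y=0$.
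\end{atom}

\begin{atom}
\label{proper action}
We claim that {\itshape for $m$ sufficiently large, the morphism $G\times Q\ra Q\times Q$ given by $(g,q)\mapsto(q,gq)$ is finite.}

It is affine and of finite type, so it suffices to verify the valuative criterion. Let $O$ be a discrete valuation ring with fraction field $K$, and let $q=(v,y)\in Q(O)$ and $g\in G(K)$ be such that $gq\in Q(O)$. We have to show $g\in G(O)$. By the theorem on elementary divisors, and after adjoining to $O$ a square root of a uniformizer, we can write
$$
g=h'\lambda(\pi)^2h.
$$
Here $h,h'\in G(O)$, the element $\pi$ is a uniformizer, and $\lambda=(\lambda_1,\ldots,\lambda_n)$ is a cocharacter of the diagonal torus. Set $d=\max|\lambda_i|$; we may assume $d>0$. Let $\nu$ be the valuation with $\nu(\pi)=1$. For a $K$-valued point $x$ of a representation, let $\nu(x)$ be the minimal valuation of its coordinates. This number is invariant under $G(O)$.

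We look at the point $(v_1,y_1)=\lambda(\pi)hq$ of $Q(K)$, which lies halfway between $q$ and $gq$. Its images under $\lambda(\pi)^{-1}$ and $\lambda(\pi)$ both have coordinates in $O$. Hence its component of weight $\chi$ has valuation at least $|\langle\chi,\lambda\rangle|$. In particular $\nu(v_1)\geq0$ and $\nu(y_1)\geq0$.

Since $V$ has only finitely many weights, there is an $\varepsilon>0$, depending only on $V$, such that
$\max_i|\langle\chi_i,\lambda\rangle|\geq\varepsilon d$
for any $n$ linearly independent weights $\chi_1,\ldots,\chi_n$ of $V$. So the weights $\chi$ of $V$ with $|\langle\chi,\lambda\rangle|<\varepsilon d$ are all orthogonal to one nontrivial cocharacter. Let $v_0$ be the sum of the corresponding components of $v_1$. Then $t(v_0)=0$ by (a), and $\nu(v_1-v_0)\geq\varepsilon d$. It follows that $\nu(t(v_1))\geq\varepsilon d$, and the equations of $Q$ give $\nu(f(v_1))\geq m\varepsilon d$. From $f(v)=h^{-1}\lambda(\pi)^{-1}f(v_1)$ we obtain
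$$
\nu(f(v))\geq(m\varepsilon-c)d,
$$
with a constant $c$ depending only on $F$.

Write the finitely many functions $P_e$ occurring in (b) as polynomials in $v$ and in the entries of $g$ and $g^{-1}$, and let $c'$ bound their degrees. These entries have valuation at least $-2d$, so $\nu(P_e(g,v))\geq-2c'd$. The numbers $\varepsilon,c,c'$ depend neither on $m$ nor on $O,q,g$, and we choose $m$ with $m\varepsilon\geq c+2c'$. Then the right-hand side of (\ref{identity}) lies in $O$. So do the $H_i(v,gv)$. Thus $u$ is integral over $O$, which means $u\in O$. Finally, $v$ and $gv$ lie in $U(O)$, so we can choose $\alpha,\beta$ such that $t_\alpha(v)$ and $t_\beta(gv)$ are units. Therefore all entries of $g$ and $g^{-1}$ lie in $O$, and the claim follows.
\end{atom}

\section{A smooth ambient space}

In this section we prove Theorem B. We produce data as in \ref{data} from a frame bundle on $X$; condition (b) will express that $X$ is separated.

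\begin{atom}
More generally, let $X$ be an algebraic stack of finite type over $R$ with finite diagonal. According to Totaro \cite[Thm.\ 1.1]{Totaro} and Gross \cite[Thm.\ A]{Gross17}, such a stack has the resolution property if and only if $X=[W/G]$ for some quasi-affine scheme $W$ with an action of $G=\GL_n$. Assume that this holds. Then $W$ is of finite type over $R$, and $G\times W\ra W\times_RW$ is finite.

The ring $B=\Gamma(W,\O_W)$ is a comodule over $\ZZ[G]$. Each comodule is the union of its subcomodules of finite type over $\ZZ$, and each of these is a quotient of a representation \cite[Prop.\ 2 and 3]{Serre}. So for finitely many elements of a subcomodule $B'\subset B$, there is an equivariant morphism from $W$ to a representation such that all linear forms pull back into $B'$, and the given elements are among these pull-backs.

Since $G$ is smooth, the radical ideal of an invariant closed subset of an affine $G$-scheme is a subcomodule. This applies to the ideal $\mathfrak b\subset B$ of the complement of the open set $W\subset\Spec(B)$. Note that $W_b=\Spec(B_b)$ is affine for all $b\in\mathfrak b$.
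\end{atom}

\begin{atom}
We first construct $t$. Choose an equivariant morphism $s:W\ra A_1$ to a representation, whose components $s_j$ lie in $\mathfrak b$ and have no common zero. The $R$-algebras $B_{s_j}$ are finitely generated. So we can enlarge $A_1$ by a direct summand to a representation $V_0$ and obtain an equivariant closed embedding of $W$ into the open set $s\neq0$ of $(V_0)_R$.

The points of $V_0$ with stabilizer of positive dimension form an invariant closed set. Its ideal is generated by the components of an equivariant morphism $t':V_0\ra A_0$ to some representation. The points of $W$ have finite stabilizers, so $t'$ vanishes nowhere on $W$. We put $A=A_0\otimes A_1$ and $t=t'\otimes s$. Then (a) holds. The components $t_\alpha$ pull back into $\mathfrak b$, so the open sets $W_\alpha\subset W$ where $t_\alpha\neq0$ form an affine covering.
\end{atom}

\begin{atom}
Next we construct $f$. Fix $\alpha,\beta,\gamma$ as in (b). On the preimage of $W_\alpha\times_RW_\beta$ in $G\times W$, the function $\gamma(g)$ is integral over $B_{t_\alpha}\otimes_RB_{t_\beta}$. Clearing denominators, we see that for large $\ell$ the function $t_\alpha(w)^\ell t_\beta(gw)^\ell\gamma(g)$ satisfies a monic equation on all of $G\times W$, whose coefficients are finite sums of products $a(w)b(gw)$ with $a,b\in B$.

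Enlarge $V_0$ to $V=V_0\oplus V_1\oplus\End(\ZZ^n)$ such that all these elements $a,b$ are pull-backs of linear forms on $V_1$. On the last summand $G$ acts by left multiplication, and $W$ is mapped to zero. We regard $t$ as a morphism on $V$; condition (a) persists.

Let $\mathfrak a$ be the kernel of $\ZZ[V]\ra B$. It is a finitely generated ideal and a subcomodule, so it is generated by the components of an equivariant morphism $f:V\ra F$. The left-hand sides of our monic equations lift to functions on $G\times V$ having the shape of the left-hand side of (\ref{identity}). These lie in the kernel of $\ZZ[G]\otimes\ZZ[V]\ra\ZZ[G]\otimes B$, which is $\ZZ[G]\otimes\mathfrak a$ by flatness. Hence (b) holds.
\end{atom}

\begin{atom}
\label{quotient}
Form $Q$ with $m$ as in \ref{proper action}. The morphism $W\ra U_R$ is a closed embedding and $f$ vanishes on $W$, so the section $y=0$ gives an equivariant closed embedding $W\subset Q_R$. Thus {\itshape $X$ is a closed substack of $[Q/G]_R$, where $[Q/G]$ is smooth and of finite type over $\ZZ$, and has finite diagonal.}

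The inertia of $[Q/G]$ is finite. So the points where it is trivial form an open substack $Y$, which is a smooth separated algebraic space. If $X$ is an algebraic space, it lies in $Y_R$. In the same way, a Deligne--Mumford stack $X$ maps to the open Deligne--Mumford substack where the inertia is unramified. Being a quotient of a quasi-affine scheme by $\GL_n$, the space $Y$ has the resolution property. This proves the first assertion of Theorem B.

The open part of $Q$ where the component in $\End(\ZZ^n)$ is invertible has the form $G\times Q'$, where $Q'$ is the locus on which this component is the identity. The scheme $Q'$ is a bundle of affine spaces over a nonempty open set of an affine space, and it is open and dense in $Y$. Hence $Y_\QQ$ is rational. By \cite[Thm.\ 1.2.1]{CLO}, the separated algebraic space $Y_\QQ$ is open and dense in a reduced proper algebraic space. The latter has a desingularization $\bar Y$ that is an isomorphism over the regular locus \cite{Temkin}. This proves the second assertion.
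\end{atom}

\section{A smooth ambient scheme}

From now on $X$ is a separated divisorial scheme of finite type over $R$. In this section we apply Section \ref{separation} to a torus. In view of the compactification, we take care that each equation has variables of its own.

\begin{atom}
Choose invertible sheaves $\shL_1,\ldots,\shL_n$ with sections $s_i$ such that the $X_{s_i}$ form an affine covering. Let $G$ be the diagonal torus of rank $n$, and let $W\ra X$ be the $G$-torsor given by the relative spectrum of $\bigoplus_{\chi\in\ZZ^n}\shL^\chi$, where $\shL^\chi=\bigotimes\shL_i^{\otimes\chi_i}$. The ring $B=\Gamma(W,\O_W)$ is $\ZZ^n$-graded, and an element $b$ of degree $\chi$ satisfies $b(gw)=\chi(g)b(w)$.

Given a point of $X_{s_i}$ and an index $j$, some $\shL_j\otimes\shL_i^{\otimes k}$ has a global section not vanishing at this point. The degrees of these $n$ sections and of $s_i$ generate $\ZZ^n$. So we find finitely many homogeneous elements $x_1,\ldots,x_r\in B$, and monomials $t_\alpha$ in them, with the following properties: the open sets $W_\alpha$ where $t_\alpha\neq0$ form an affine covering of $W$, and {\itshape for each $\alpha$ the degrees of the $x_i$ occurring in $t_\alpha$ generate $\ZZ^n$}. Adding further elements $x_i$, we may assume that they generate each $B_{t_\alpha}$ over $R[t_\alpha^{-1}]$.
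\end{atom}

\begin{atom}
Let $e=(\alpha,\beta,\chi)$ run through the triples where $\chi$ or $-\chi$ is a standard basis vector of $\ZZ^n$. Since $X$ is separated, the morphism
$$
G\times(W_\alpha\cap W_\beta)\longrightarrow W_\alpha\times_RW_\beta
$$
is a closed embedding. Hence $\chi(g)=\sum a'_k(w)b'_k(gw)$ for certain homogeneous $a'_k\in B_{t_\alpha}$ and $b'_k\in B_{t_\beta}$. Comparing degrees in $g$ and in $w$, we may discard all summands except those with $\deg b'_k=\chi=-\deg a'_k$. Setting $g=1$ and clearing denominators, we obtain relations
$$
(t_\alpha t_\beta)^\ell=\sum_ka_{ek}b_{ek},\qquad
\deg a_{ek}=\ell\deg t_\alpha-\chi,\quad \deg b_{ek}=\ell\deg t_\beta+\chi
$$
in $B$. By adding zeros, we arrange that each sum has at least three terms.

Let $V$ be the representation whose coordinates are {\itshape independent} variables, again called $x_i,a_{ek},b_{ek}$, of the given degrees. We take the monomials $t_\alpha$ as the components of $t$, and the polynomials
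$$
f_e=(t_\alpha t_\beta)^\ell-\sum_ka_{ek}b_{ek}
$$
as the components of $f$. The torus acts freely where $t\neq0$, so \ref{data}(a) holds. With $\psi=\deg b_{ek}$ we have
$$
t_\alpha(v)^\ell t_\beta(gv)^\ell\chi(g)-\sum_ka_{ek}(v)b_{ek}(gv)=\psi(g)f_e(v),
$$
so \ref{data}(b) holds as well. Form $Q$ with $m$ as in \ref{proper action}. As before, $W$ is an invariant closed subscheme of $Q_R$. The quotient $Y=Q/G$ is a scheme, covered by the quotients of the invariant affine open sets $t_\alpha\neq0$. We conclude that {\itshape $Y$ is an integral, smooth, separated $\ZZ$-scheme, and $X$ is a closed subscheme of $Y_R$.}
\end{atom}

\begin{atom}
\label{toric}
We need a toric description of $Y$. Write $z_i$, $i\in I$, for the totality of the variables $x,a,b,y$. Let $M\subset\ZZ^I$ be the lattice of Laurent monomials of degree zero, $N$ its dual, and $T=\Spec\ZZ[M]$. We regard elements of $M$ as linear forms on $N_\RR$. Let $\rho_i\in N$ be the exponent of $z_i$. In the following, all cones are rational and polyhedral.

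By a {\itshape cone complex} we mean a finite ordered set $\Sigma$ with a smallest element, together with a strictly convex cone in $N_\RR$ for each $\sigma\in\Sigma$, such that the elements $\tau\leq\sigma$ correspond bijectively, and compatibly with the order, to the faces of this cone. Different cones are allowed to overlap in $N_\RR$. The affine toric schemes $P_\sigma=\Spec\ZZ[\sigma^\vee\cap M]$ are glued along common faces to a possibly non-separated scheme $P_\Sigma\supset T$. If $K$ is a discretely valued field with valuation ring $O$, a point of $T(K)$ has a {\itshape valuation vector} in $N$. Its extensions to $O$-valued points of $P_\Sigma$ correspond bijectively to those $\sigma\in\Sigma$ that contain this vector in their relative interior.

Let $I_\alpha\subset I$ index the variables not occurring in $t_\alpha$. The degrees of the other variables generate $\ZZ^n$, so the projection $M\ra\ZZ^{I_\alpha}$ is surjective. Thus the $\rho_i$ with $i\in I_\alpha$ are part of a basis of $N$; let $\sigma_\alpha$ be the cone they generate. From now on $\Sigma$ denotes the cone complex formed by all subsets of the sets $I_\alpha$. Then $P_\Sigma=(U\times\Hom(A^{\otimes m},F))/G$, and $Y$ is a closed subscheme of $P_\Sigma$.
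\end{atom}

\begin{atom}
\label{terms}
The equations (\ref{equations}) now take the form
$$
\tau_{e0}=\sum_{j\geq1}\tau_{ej},
$$
where $\tau_{e0}=(t_\alpha t_\beta)^\ell$, and the remaining {\itshape terms} $\tau_{ej}$ are the monomials $a_{ek}b_{ek}$ and $t_Jy_{eJ}$. Each of the remaining terms contains, with exponent one, a variable that occurs in no other term of any equation. Put $\omega_{ej}=\tau_{ej}/\tau_{e0}$. Then the $\omega_{ej}$ with $j\geq1$, for all $e$ together, are part of a basis of $\ZZ^I$, and hence part of a basis of $M$.

Consequently $Y^\circ=Y\cap T$, which is defined by the equations $\sum_{j\geq1}\omega_{ej}=1$, is an open subscheme of an affine space over $\ZZ$, and none of its fibres is empty. The scheme $Y$ is the closure of $Y^\circ$ in $P_\Sigma$.

Let $\Lambda\subset N_\RR$ be the set of all $v$ such that, for each $e$, the minimum of the numbers $\omega_{ej}(v)$, $j\geq0$, is attained at least twice. This is a finite union of cones. The valuation vector of any point of $Y^\circ(K)$ lies in $\Lambda$. Conversely, each $v\in\Lambda\cap N$ is the valuation vector of a point of $Y^\circ$ over $\QQ((\pi))$. To see this, give all terms of an equation except one minimal term the prescribed valuations and general leading coefficients, and solve for the last one. Since $Y$ is separated, we infer from \ref{toric}:
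\begin{itemize}
\item[(i)] {\itshape Each point of $\Lambda$ lies in the relative interior of at most one $\sigma\in\Sigma$.}
\end{itemize}
Indeed, all sets involved are rational, so it is enough to check this for lattice points. Moreover, in each equation at least two of the terms $a_{ek}b_{ek}$ do not contain a given variable $z_i$. So $\rho_i\in\Lambda$, and we obtain:
\begin{itemize}
\item[(ii)] {\itshape Each $\sigma\in\Sigma$ is generated by vectors in $\Lambda$.}
\end{itemize}
Together, (i) and (ii) show that different elements of $\Sigma$ give different cones in $N_\RR$.
\end{atom}

\section{A completion lemma for cones}
\label{completion}

In this section $\Lambda\subset N_\RR$ is any nonempty finite union of cones, and $\Sigma$ is any nonempty finite set of strictly convex cones, closed under passing to faces, that satisfies \ref{terms}(i) and (ii). We show that {\itshape $\Sigma$ is contained in a finite set $\Sigma'$ of strictly convex cones, closed under passing to faces, such that each point of $\Lambda$ lies in the relative interior of exactly one cone of $\Sigma'$.} For $\Lambda=N_\RR$ this is the completion theorem for fans \cite{Sumihiro}, \cite{EI}. In general the cones overlap outside $\Lambda$, and we have to work with their non-convex traces on $\Lambda$.

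\begin{atom}
\label{cells}
A {\itshape conical set} is a nonempty finite union of cones. A function on it is {\itshape piecewise linear} if the set is covered by finitely many cones on each of which the function is given by an element of $M$. By checking on generators of these cones, one sees:
\begin{itemize}
\item[(L)] If $\varphi$ and $\psi\geq0$ are piecewise linear, and $\varphi\leq0$ wherever $\psi=0$, then $\varphi\leq k\psi$ for all large integers $k$.
\end{itemize}
A {\itshape cell} is a set $c=\sigma\cap\Lambda$, where $\sigma$ is a strictly convex cone. Its convex hull $\hat c$ is a strictly convex cone with $\hat c\cap\Lambda=c$. The {\itshape faces} of $c$ are the zero sets in $c$ of those $u\in M$ with $u\geq0$ on $c$. Taking convex hulls identifies them with the faces of $\hat c$.

A {\itshape cell structure} $\Delta$ on a conical set $A\subset\Lambda$ assigns to each $v\in A$ a cell $\Delta(v)$ with $v\in\Delta(v)\subset A$. We require that only finitely many cells occur, and that for $w\in\Delta(v)$ the cell $\Delta(w)$ is the smallest face of $\Delta(v)$ containing $w$. The case $w=v$ says:
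\begin{itemize}
\item[(F)] If $u\in M$ is nonnegative on $\Delta(v)$ and $u(v)=0$, then $u$ vanishes on $\Delta(v)$.
\end{itemize}
We call $\Delta$ {\itshape complete} if $A=\Lambda$. A nonempty subset $C\subset A$ is a {\itshape subcomplex} if $\Delta(v)\subset C$ for all $v\in C$; it inherits a cell structure. Cell structures on two sets that agree on the intersection define a cell structure on the union. We say that $\Delta'$ {\itshape refines} $\Delta$ if $\Delta'(v)\subset\Delta(v)$ for all $v$. Subcomplexes remain subcomplexes under refinement.
\end{atom}

\begin{atom}
\label{blowup}
Let $\Delta$ be a cell structure. We call a function $\varphi$ {\itshape concave} if on each cell $\Delta(v)$ it is the minimum of finitely many elements of $M$. A {\itshape support} of $\varphi$ at $v$ is an element $u\in M$ with $u\geq\varphi$ on $\Delta(v)$ and $u(v)=\varphi(v)$. Then
$$
c_u=\{w\in\Delta(v)\mid u(w)=\varphi(w)\}
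$$
is a cell, and we define $\Delta[\varphi](v)$ as its smallest face containing $v$. This does not depend on $u$, because for a second support $u'$ the set $c_u\cap c_{u'}$ is a face of both $c_u$ and $c_{u'}$. For $w\in c_u$, the element $u$ is also a support at $w$, and $\Delta(w)\cap c_u$ is a face of $c_u$. It follows that $\Delta[\varphi]$ is a cell structure. We call it the {\itshape blow-up} of $\varphi$.

The blow-up refines $\Delta$, and $\varphi$ is given by an element of $M$ on each of its cells. {\itshape Any cell structure $\Delta'$ with these two properties refines $\Delta[\varphi]$.} Indeed, (F) applied to $u-\varphi$ gives $\Delta'(v)\subset c_u$, and a second application shows that $\Delta'(v)$ lies in each face of $c_u$ containing $v$.

The cell $\Delta[\varphi](v)$ depends only on $\Delta(v)$ and the restriction of $\varphi$ to it. If $\varphi\geq0$ and $\varphi$ vanishes on a subcomplex $A$, we speak of a blow-up {\itshape away from $A$}. It does not change the cell structure on $A$.
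\end{atom}

\begin{atom}
\label{extension}
Let $\Delta$ be complete, and let $\varphi\geq0$ be a piecewise linear function on a conical set $C\subset\Lambda$. We claim that {\itshape there is a concave function $\tilde\varphi\geq0$ on $\Lambda$ with $\tilde\varphi\geq\varphi$ on $C$, such that equality holds on each cell $\Delta(v)\subset C$ on which $\varphi$ is a minimum of finitely many elements of $M$.}

For a cell $c$, let $E(c)$ be the set of all $u\in M$ with $u\geq0$ on $c$ and $u\geq\varphi$ on $c\cap C$. Let $c'\subset c$ be the face cut out by $u_0\in M$. Then $E(c)\subset E(c')$, and by (L) each $u\in E(c')$ satisfies $u+ku_0\in E(c)$ for large $k$. So $E(c)$ and $E(c')$ have the same restrictions to $c'$. The case $c'=\{0\}$ shows that $E(c)$ is nonempty. As an ideal in the finitely generated monoid $\hat c^\vee\cap M$, it is finitely generated. Hence the functions $\min_{u\in E(c)}u$ on the cells $c=\Delta(v)$ glue to a concave function, which has the required properties.

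We note two consequences. First, a nonnegative concave function on a subcomplex extends to a nonnegative concave function on $\Lambda$. Second, each subcomplex $A$ is the zero set of a concave function $h_A\geq0$. For this, apply the claim to any piecewise linear $\varphi\geq0$ on $\Lambda$ with zero set $A$. Such a $\varphi$ exists: for a cell defined by inequalities $u_i\geq0$ take $\max(0,-u_1,\ldots,-u_r)$, and then take the minimum over the cells in $A$.
\end{atom}

\begin{atom}
\label{thin}
Let $\Delta$ be complete, $A$ a subcomplex, and $D\subset\Lambda$ a conical set such that $A\cap D$ is a subcomplex. Then
$$
C=\{v\in\Lambda\mid\Delta(v)\text{ does not meet }A\setminus D\}
$$
is a subcomplex with $A\cap C=A\cap D$. We claim that {\itshape after a blow-up away from $A$, each cell $\Delta(v)$ that meets $A\setminus D$ satisfies $\Delta(v)\cap D\subset A$.}

By (L) we have $h_C\leq kh_A$ on $D$ for some $k\geq0$. We blow up
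$$
\varphi=\min(h_C,(k+1)h_A).
$$
Suppose that $c=\Delta[\varphi](v)$ contains a point $w\in A\setminus D$. Let $\psi$ be one of the two functions $h_C$, $(k+1)h_A$ with $\psi(v)=\varphi(v)$. A support $u$ of $\psi$ at $v$ is also a support of $\varphi$. So $\varphi=u\geq\psi$ on $c$, which means $\varphi=\psi$ on $c$. Since $\varphi(w)=0<h_C(w)$, we must have $\psi=(k+1)h_A$. On $c\cap D$ this gives $(k+1)h_A\leq h_C\leq kh_A$, hence $h_A=0$. This proves the claim.

If $C$ is formed after this blow-up, then {\itshape $D$ is contained in $C$}. Otherwise there is a $v\in D$ whose cell meets $A\setminus D$. By the claim, $v$ lies in the subcomplex $A\cap D$. So $\Delta(v)\subset D$, a contradiction.
\end{atom}

\begin{atom}
\label{chow}
Let $\Delta$ and $\Delta'$ be complete cell structures that agree on a common subcomplex $A$. We claim that {\itshape some sequence of blow-ups away from $A$ turns $\Delta$ into a refinement of $\Delta'$.}

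Let $D$ be one of the finitely many cells of $\Delta'$. It suffices to achieve $\Delta(v)\subset D$ for all $v\in D$, because this property persists under refinement. The set $A\cap D$ is a subcomplex for $\Delta$. By \ref{thin} we may assume that $D$ lies in a subcomplex $C$ with $A\cap C=A\cap D$.

Suppose $D$ is defined in $\Lambda$ by the inequalities $u_i\geq0$, and put $\mu=\min(0,u_1,\ldots,u_r)$. By (L), the concave function $\varphi=\mu+kh_A$ is nonnegative on $C$ for large $k$, and it vanishes on $A\cap C$. Extend it by zero from $C$ to $C\cup A$, then by \ref{extension} to $\Lambda$, and blow it up. Let $v\in D$, and let $u$ be a support of $h_A$ at $v$. Then $ku$ is a support of $\varphi$. So $ku=\varphi\leq\mu+ku$ holds on $\Delta[\varphi](v)$. Thus $\mu=0$ on this cell, which therefore lies in $D$.
\end{atom}

\begin{atom}
\label{nagata}
Now we prove that {\itshape each cell structure on a conical set $A\subset\Lambda$ extends to a complete one}. We use induction on the number of its cells needed to cover $A$.

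If $A$ is a single cell $c$, choose an ordinary complete fan in $N_\RR$ containing $\hat c$. For $v\in\Lambda$ in the relative interior of a cone $\sigma$ of this fan, let $\Delta(v)$ be the smallest face of $\sigma\cap\Lambda$ containing $v$. This is the desired extension.

Otherwise write $A=A_1\cup A_2$, where the $A_i$ are subcomplexes whose cell structures have complete extensions $\Delta_i$. Put $A_0=A_1\cap A_2$. Choose piecewise linear functions $h_i\geq0$ on $\Lambda$ with zero sets $A_i$, and let
$$
D_1=\{h_1\leq h_2\},\qquad D_2=\{h_2\leq h_1\}.
$$
These conical sets cover $\Lambda$, and we have $A_i\subset D_i$ and $A_1\cap D_2=A_0=A_2\cap D_1$. We blow up $\Delta_1$ as in \ref{thin} for the pair $(A_1,D_2)$, and $\Delta_2$ for the pair $(A_2,D_1)$. This gives subcomplexes $C_i$ for $\Delta_i$ with
$$
C_1\supset D_2,\qquad C_2\supset D_1,\qquad A_i\cap C_i=A_0.
$$

By \ref{chow}, there are sequences of blow-ups away from $A_0$ such that $\Delta_1'=\Delta_1[\varphi_1]\cdots[\varphi_r]$ refines $\Delta_2$, and $\Theta=\Delta_2[\psi_1]\cdots[\psi_s]$ refines $\Delta_1'$. The universal property in \ref{blowup} shows, by induction on $j$, that $\Delta_1'[\psi_1]\cdots[\psi_j]$ refines $\Delta_2[\psi_1]\cdots[\psi_j]$ and is refined by $\Theta$. For $j=s$ it therefore equals $\Theta$. So $\Theta$ arises from {\itshape each} of the two $\Delta_i$ by a sequence of blow-ups away from $A_0$.

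In the sequence starting with $\Delta_i$, we successively restrict each function to $C_i$, extend it by zero to $C_i\cup A_i$, and extend it by \ref{extension} to $\Lambda$. Blowing up these modified functions, we obtain a refinement $\Theta_i$ of $\Delta_i$ that agrees with $\Theta$ on $C_i$ and with the given structure on $A_i$.

The set $C_2$ is a subcomplex for $\Theta_1$. Indeed, for $v\in C_2\cap C_1$ we have $\Theta_1(v)=\Theta(v)\subset\Delta_2(v)\subset C_2$. For $v\notin C_1$, the cell $\Delta_1(v)$ meets $D_2$ only inside $A_1\subset D_1$ by \ref{thin}, so $\Theta_1(v)\subset\Delta_1(v)\subset D_1\subset C_2$. By symmetry, $C_1$ is a subcomplex for $\Theta_2$. The structures $\Theta_1$ on $C_2$ and $\Theta_2$ on $C_1$ both agree with $\Theta$ on $C_1\cap C_2$, so they glue to a complete cell structure. It extends the given one because $A_1\subset C_2$ and $A_2\subset C_1$.
\end{atom}

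\begin{atom}
We return to $\Sigma$. For $v\in\Lambda$ in the relative interior of $\sigma\in\Sigma$, put $\Delta(v)=\sigma\cap\Lambda$. This is well defined by (i), and the convex hull of this cell is $\sigma$ by (ii). So we obtain a cell structure on the union of the sets $\sigma\cap\Lambda$. Extend it by \ref{nagata} to a complete cell structure $\Delta$. Let $\Sigma'$ consist of $\Sigma$ and of all faces of the convex hulls of the cells $\Delta(v)$.

Each $v\in\Lambda$ lies in the relative interior of the convex hull of $\Delta(v)$. Conversely, if $v$ lies in the relative interior of $\sigma\in\Sigma'$, then $\sigma$ is the convex hull of $\Delta(v)$. This holds by construction for $\sigma\in\Sigma$, and by the definition of a cell structure for the other cones. So $\Sigma'$ has the required property.
\end{atom}

\section{A smooth compactification}

In this section we finish the proof of Theorem A by embedding $Y$ as an open subscheme into a smooth proper $\ZZ$-scheme. We use the notation of \ref{toric} and \ref{terms}. In general $Y$ is not transversal to the toric strata, and we are not allowed to change it. The idea is to ask for transversality only after some of the variables $y_{eJ}$ have been eliminated.

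\begin{atom}
\label{subdivide}
Call a cone {\itshape regular} if it is generated by part of a basis of $N$. Each cone complex has a subdivision into regular cones that leaves its regular cones untouched \cite[I, \S2 and II, \S2]{KKMS}. We apply this to the complex $\Sigma'$ from Section \ref{completion}, and keep the notation. Then $\Sigma'$ is regular and contains $\Sigma$.

The rays of $\Sigma$ that belong to the variables $y_{eJ}$ will be called {\itshape special}. For a cone $\sigma$, let $\sigma^\flat$ be the face spanned by its non-special rays. These faces form a cone complex $\Sigma^\flat\subset\Sigma'$. Subdivide $\Sigma^\flat$ into the domains of linearity of the functions
$$
v\longmapsto\min_{j\geq0}\omega_{ej}(v),
$$
and then into regular cones as above. Taking joins with the special rays, we obtain a regular subdivision $\bar\Sigma$ of $\Sigma'$.

This process does not affect $\Sigma$. Indeed, take $J=(\alpha,\ldots,\alpha)$. The term $t_Jy_{eJ}$ contains no variable that belongs to a non-special ray of $\sigma_\alpha$. So it realizes the minimum on all of $\sigma_\alpha^\flat$, and the functions above are linear there. Summing up, $\bar\Sigma$ is a regular cone complex containing $\Sigma$, with the following properties.
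\begin{itemize}
\item[(i)] Each point of $\Lambda$ lies in the relative interior of exactly one $\sigma\in\bar\Sigma$.
\item[(ii)] For each $\sigma\in\bar\Sigma$ and each $e$, there is an index $j(e)$ such that $\omega_{e,j(e)}\leq\omega_{ej}$ on $\sigma^\flat$ for all $j$.
\end{itemize}
\end{atom}

\begin{atom}
Let $\bar Y\subset P_{\bar\Sigma}$ be the schematic closure of $Y^\circ$. It contains $Y$ as an open subscheme. Let $O$ be a discrete valuation ring with fraction field $K$. The valuation vector of a point in $Y^\circ(K)$ lies in $\Lambda$. By \ref{subdivide}(i) the point extends uniquely to an $O$-valued point of $P_{\bar\Sigma}$, and this extension factors through $\bar Y$. For a scheme of finite type over a noetherian base, it suffices to check existence and uniqueness in the valuative criterion for $K$-valued points of a dense open subscheme \cite[Limits of Schemes, Refined Noetherian valuative criteria]{Stacks}. Hence {\itshape $\bar Y$ is proper over $\ZZ$.}
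\end{atom}

\begin{atom}
\label{eliminate}
To prove smoothness, fix $\sigma\in\bar\Sigma$ and indices $j(e)$ as in \ref{subdivide}(ii). Extend the primitive generators of $\sigma$ to a basis of $N$, and use the dual basis as coordinates on $P_\sigma$.

Let $S$ be the set of those $e$ for which $\tau_{e,j(e)}$ has the form $t_Jy_{eJ}$, where the special ray of $y_{eJ}$ belongs to $\sigma$. For $e\in S$, let $\xi_e$ be the coordinate dual to this ray. Define monomials
$$
\eta_{ej}=\begin{cases}
\xi_e\,\tau_{ej}/\tau_{e,j(e)}&\text{if }e\in S,\\
\tau_{ej}/\tau_{e,j(e)}&\text{if }e\notin S.
\end{cases}
$$
They have nonnegative order along the non-special rays of $\sigma$ by the choice of $j(e)$. Along a special ray, exactly one term of one equation has order one, and all other terms have order zero. It follows that the $\eta_{ej}$ are regular functions on $P_\sigma$. It also follows that none of them involves a coordinate $\xi_{e'}$ with $e'\in S$, except for $\eta_{e',j(e')}=\xi_{e'}$ itself.

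Let $Z\subset P_\sigma$ be the closed subscheme defined by the functions
$$
\Phi_e=\eta_{e0}-\sum_{j\geq1}\eta_{ej}.
$$
Then $Z\cap T=Y^\circ$. Write $P_\sigma=\Aff^S\times P'$, where the $\xi_e$ are the coordinates on the first factor. For $e\in S$, the equation $\Phi_e=0$ expresses $\xi_e$ as a function on $P'$. The remaining $\Phi_e$ are functions on $P'$. So $Z$ projects isomorphically onto the subscheme $Z'\subset P'$ defined by the $\Phi_e$ with $e\notin S$.
\end{atom}

\begin{atom}
By \ref{terms}, the monomials $\eta_{ej}$ with $e\notin S$ and $j\neq j(e)$ are part of a basis of $M$. Consider a geometric fibre of $P'\ra\Spec\ZZ$, and a torus orbit $\Omega$ in it that meets $Z'$. Each of these monomials either vanishes on $\Omega$ or is a character of the torus $\Omega$, and those of the second kind are part of a basis of its character group. Since $\eta_{e,j(e)}=1$ and $\Phi_e$ has a zero on $\Omega$, each $e\notin S$ contributes at least one monomial of the second kind. So the $\Phi_e$ with $e\notin S$ restrict to non-constant affine linear functions in pairwise disjoint sets of coordinates on $\Omega$. In particular, their differentials are linearly independent at each point.

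By the Jacobian criterion, $Z'$ is smooth over $\ZZ$. Moreover, in each geometric fibre it meets each orbit in the expected codimension or not at all. So its intersection with the open orbit is dense in this fibre of $Z'$. This intersection is a nonempty open subset of an affine space. Hence $Z\cong Z'$ is smooth over $\ZZ$ with geometrically integral fibres. The open subscheme $Y^\circ\subset Z$ meets every fibre, so it is dense in every fibre, and $Z=\bar Y\cap P_\sigma$.

We conclude that {\itshape $\bar Y$ is smooth and proper over $\ZZ$, with geometrically integral rational fibres.} The composition $X\subset Y_R\subset\bar Y_R$ is the embedding asserted in Theorem A.

Conversely, a smooth proper $\ZZ$-scheme $\bar Y$ is regular, separated and noetherian, hence divisorial. So is $\bar Y_R$, being affine over $\bar Y$, and so are its subschemes. This completes the proof of Theorem A.
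\end{atom}

\end{document}
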